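\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.75cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\vth}{\vartheta}
\newcommand{\vep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\arccosh}{arccosh}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

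\begin{document}
\title[Ancient Mean Curvature Flows of Every Genus]{Topology and Multiplicity\\ for Ancient Mean Curvature Flows in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every closed orientable surface occurs as an embedded ancient mean curvature flow in $\R^3$.
At very negative times, our flow of genus $g$ consists of two nearly concentric spheres joined by $g+1$ catenoidal necks.
Its tangent flow at $-\infty$ is the shrinking sphere with multiplicity two.
Thus multiplicity one fails at $t=-\infty$, even for connected flows whose tangent flow is compact.
The maximal curvature is $|t|^{1/2}(\log|t|)^{(7-g)/8+o(1)}$ as $t\to-\infty$.

Self-shrinkers of fixed genus cannot degenerate in this way, and the time derivative absorbs the obstruction.
The proof combines an $L^2$ estimate for the normal speed, a spectral gap on the evolving surface, and shooting in one parameter.
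\end{abstract}

\maketitle

\section{Introduction}
\subsection{Ancient solutions, topology, and multiplicity}
A family of surfaces $M_t\subset\R^3$ moves by mean curvature if
\begin{equation}\label{mcf}
\partial_tx=-H\nu .
\end{equation}
It is \emph{ancient} if it exists for all sufficiently negative $t$.
Convex noncollapsed ancient flows in $\R^3$ have been classified \cite{BC19,ADS20}.
Without such assumptions, two basic questions arise for closed, connected, embedded ancient flows.
\begin{enumerate}
\item[(Q1)] Which genera occur?
\item[(Q2)] Can $|t|^{-1/2}M_t$ converge, as $t\to-\infty$, to a nonflat self-shrinker with multiplicity greater than one?
\end{enumerate}

For (Q1), genus zero is realized by spheres, ovals, and pancakes \cite{Wa11,BLT21}.
Genus one is realized by Angenent's shrinking torus \cite{An92} and by the flows of Bourni, Langford, and Mramor \cite{BLM21}.
The closed examples of higher genus known to us are self-shrinkers and the flows that leave them along unstable directions \cite{CMa22}.
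Closed shrinkers of large genus were constructed by M\o ller \cite{Mo11} and by Kapouleas and McGrath \cite{KM23}, and Ketover \cite{Ke16} found shrinkers with Platonic symmetry.
Buzano, Nguyen, and Schulz \cite{BNS25} obtained shrinkers of every genus, but these are noncompact.

Question (Q2) is the backward version of Ilmanen's multiplicity one conjecture.
Bamler and Kleiner \cite{BK23} proved that conjecture for finite-time singularities in $\R^3$.
Higher multiplicity is known to occur for planes: at $t=-\infty$ for pancakes, and at $t=+\infty$ for the immortal flow of Chen and Sun \cite{CS23}.
Two concentric shrinking spheres show that connectedness is needed in (Q2).

To our knowledge, neither question had been settled. We answer both with one construction.
It has no self-similar analog: by the compactness theorem of Colding and Minicozzi \cite{CM12}, embedded shrinkers with bounded genus and area ratios cannot converge to a double sphere.

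\subsection{Main geometric result}
Let $S:=\{|x|=2\}$, so that $\sqrt{-t}\,S$ solves \eqref{mcf}.
We call a finite set $P\subset S$ \emph{regular} if it is an orbit of a finite group $G\subset SO(3)$ and its points have nontrivial stabilizers.
For every $k\ge1$, a set of $k$ equally spaced points on the equator is regular.
Indeed, take $G$ generated by the rotation through $2\pi/k$ about the polar axis and the half-turn about one of the points.
The vertex sets of the Platonic solids are also regular.

Recall that the entropy of a surface is $\Ent(M):=\sup_{x_0\in\R^3,\,s>0}(4\pi s)^{-1}\int_Me^{-|x-x_0|^2/(4s)}$.

\begin{theorem}[Main geometric result]\label{thm:geo}
Let $g\ge0$, and let $P\subset S$ be a regular set of $g+1$ points.
There is a smooth solution $(M_t)_{t\le-1}$ of \eqref{mcf} consisting of closed, connected, embedded surfaces of genus $g$, with the following properties as $t\to-\infty$.
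\begin{enumerate}
\item[(i)] The surfaces $|t|^{-1/2}M_t$ converge as varifolds to $S$ with multiplicity two. The convergence is smooth and two-sheeted away from $P$.
\item[(ii)] The entropy satisfies $\Ent(M_t)\le8/e$ and $\Ent(M_t)\to8/e$.
\item[(iii)] Near each point of $|t|^{1/2}P$, the two sheets are joined by a neck of waist radius
\[
|t|^{-1/2}(\log|t|)^{\frac{g-7}{8}+o(1)}.
\]
After translation and dilation to unit waist, the neck converges smoothly to a catenoid.
\item[(iv)] The curvature satisfies $\max_{M_t}|A|=|t|^{1/2}(\log|t|)^{\frac{7-g}{8}+o(1)}$. In particular, the flow is of Type~II and its curvature is unbounded.
\end{enumerate}
\end{theorem}

Thus every genus occurs in (Q1), and the answer to (Q2) is yes.

\subsection{Rescaled formulation and analytic construction}
Write $M_t=\sqrt{-t}\,N_\tau$ with $\tau=-\log(-t)$. Then \eqref{mcf} becomes
\begin{equation}\label{rmcf}
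\partial_\tau x=V\nu,\qquad V:=\tfrac12\zeta-H,\qquad \zeta:=\la x,\nu\ra .
\end{equation}
For $x\ne0$, we write $x=e^{z/2}y$ with $y\in S$ and $z\in\R$, and we set
\[
h(x):=\tfrac14|x|^2-1=e^z-1,\qquad r(x):=\dist_S(y,P)\le2\pi .
\]
A \emph{radial graph} is a surface of the form $z=u(y)$.
If $N$ bounds the bounded region $\Omega$, we define its Gaussian measure, waist radius, and mean half-thickness by
\[
d\gamma:=e^{-h}\,d\cH^2|_N,\qquad \rho:=\min_Nr,\qquad w:=\frac1{32\pi}\int_\Omega e^{-h}\,dx .
\]
Let $\cC$ be the catenoid of waist radius one, and $\cC_R$ the part within distance $R$ of its axis.

\begin{theorem}[Main analytic result]\label{thm:an}
Let $P$ be a regular set of $k$ points with group $G$.
There is a smooth $G$-invariant solution $(N_\tau)_{\tau\le0}$ of \eqref{rmcf} consisting of closed, connected, embedded surfaces of genus $k-1$, with $r|A|\le5$.
As $\tau\to-\infty$, we have $w\to0$, $\rho\to0$, and the following.
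\begin{enumerate}
\item[(i)] The set $N_\tau\cap\{r\ge2\rho\}$ consists of two radial graphs, which converge smoothly to $S$ away from $P$. Moreover, $\max_{N_\tau}|h|\le(1+o(1))w$ and $\gamma(N_\tau)\to32\pi$.
\item[(ii)] For each $R\ge2$, the set $N_\tau\cap\{r\le R\rho\}$ eventually consists of $k$ annuli. After a rigid motion and dilation by $1/\rho$, each converges smoothly to $\cC_R$.
\item[(iii)] The two scales satisfy
\begin{equation}\label{law}
w=(1+o(1))\,\rho\log\frac1\rho,\qquad \dot w=w-\Big(\frac k8+o(1)\Big)\rho .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
We make no claim about uniqueness, about multiplicities greater than two, or about the singularities that these flows eventually form.
\end{remark}

\subsection{Proof strategy and relation to previous work}
\leavevmode

\smallskip\noindent\textbf{(1) Parabolic balance.}
The guiding idea is taken from Chen, Kim, and Musso \cite{CKM26}.
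Positive Yamabe bubbles placed on a polygon cannot be in equilibrium, but they showed that the unbalanced interaction drives an ancient flow.
Earlier instances of this principle appear in \cite{DPS18,BKa17,dPG18}.
Here catenoids take the place of bubbles.
The first relation in \eqref{law} is the matching condition familiar from doubling constructions; see \cite{KM23}.
Setting $\dot w=0$ in the second would force $k\sim8\log(1/\rho)$, so a static doubling needs many necks.
For fixed $k$, the time derivative takes up the difference, and the sheets merge as $\tau\to-\infty$.

\smallskip\noindent\textbf{(2) Estimates on the evolving surface.}
In contrast to \cite{CKM26}, we do not correct an approximate solution.
The speed $V$ solves a linear equation on the actual flow, and its $L^2$ norm is invariant under scaling.
The bound $\|V\|\le\Lambda w$ identifies the necks, through Schoen's characterization of the catenoid \cite{Sc83}, and it yields \eqref{law}.

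\smallskip\noindent\textbf{(3) The unstable mode.}
Among $G$-invariant functions, the linearized operator has one eigenvalue of order $\rho^{-2}$.
We show that all others are at most $2$, using $\zeta$ as an almost exact eigenfunction.
This gives a cone condition of the type used by Merle and Zaag \cite{MZ98}, and a Wa\.zewski shooting argument removes the instability.
The closest earlier use of shooting to keep a neck between two merging sheets is that of Chen and Sun \cite{CS23}.
Their argument relies on rotational symmetry, which closed surfaces of genus at least two cannot have.

\subsection{Organization of the paper}
Section~\ref{sec:main} states three a priori estimates and deduces Theorem~\ref{thm:an} from them.
Section~\ref{sec:shape} proves the two that concern the shape of the surface, and Section~\ref{sec:mode} proves the one on the unstable mode.
Section~\ref{sec:geo} proves Theorem~\ref{thm:geo}.
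The initial surfaces are built in Appendix~\ref{app}.

\subsection{Notation and conventions}
The normal $\nu$ points out of $\Omega$, $A=\nabla\nu$, and $H=\tr A$.
We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and inner product of $L^2(\gamma)$.
Integrals over parts of $N$, including curves, carry the weight $e^{-h}$.
The gradient on $N$ is $\nabla$, and the gradient on $S$ is $D$.
The \emph{tilt} is $\vth:=|x^\top|/|x|$. A dot means $d/d\tau$.
We fix $r_0\in(0,1)$ such that the discs of radius $3r_0$ about the points of $P$ are disjoint.
Constants $c,C,C_m>0$ depend only on $P$, $G$, the index $m$, and auxiliary functions chosen once and for all.

\section{Proof of Theorem \ref{thm:an}}\label{sec:main}
\subsection{Setup}
Define
\[
\cL:=\Delta-\tfrac12\la x,\nabla\,\cdot\,\ra,\qquad L:=\cL+|A|^2+\tfrac12,\qquad
Q(\phi):=\int|\nabla\phi|^2-(|A|^2+\tfrac12)\phi^2 .
\]
Both operators are symmetric in $L^2(\gamma)$, and $Q(\phi)=-(L\phi,\phi)$.
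Let $\mathbf g$ be the induced metric. The standard variation formulas along \eqref{rmcf} are
\begin{equation}\label{var}
\begin{gathered}
\partial_\tau\mathbf g=2VA,\qquad \partial_\tau|A|^2=-2\la A,\nabla^2V\ra-2V\tr A^3,\\
\partial_\tau d\gamma=-V^2d\gamma,\qquad \partial_\tau V=LV .
\end{gathered}
\end{equation}
The identities $\Delta x=-H\nu$ and $\Delta\zeta=H+\la x,\nabla H\ra-|A|^2\zeta$ give
\begin{equation}\label{ids}
\partial_\tau h=\cL h+h=\tfrac12V\zeta,\qquad L\zeta-\zeta=-V-\la x,\nabla V\ra .
\end{equation}
In the coordinates $(y,z)$, the Euclidean metric is $e^z(\mathbf g_S+dz^2)$. Hence, on a radial graph,
\begin{equation}\label{graph}
d\gamma=e^{u-h}\sqrt{1+|Du|^2}\,dy,\qquad e^{u-h}=1+O(u^2),\qquad
\vth=\frac{|Du|}{\sqrt{1+|Du|^2}}=\frac{2|\nabla h|}{|x|}.
\end{equation}

Since the catenoid is unstable,
\[
\mu_0:=\sup\Big\{\int_\cC|A|^2\phi^2-|\nabla\phi|^2:\ \phi\in C_c^\infty(\cC),\ \int_\cC\phi^2=1\Big\}>0 .
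\]
Replacing $\phi^2$ by its average over the isometries of $\cC$ does not decrease the quotient.
We may therefore fix a smooth, compactly supported function $\phi_0\ge0$ of the distance to the axis such that
\begin{equation}\label{phi0}
k\int_\cC\phi_0^2=1,\qquad k\int_\cC|A|^2\phi_0^2-|\nabla\phi_0|^2\ge0.95\,\mu_0 .
\end{equation}
Put $\phi_\delta:=\delta^{-1}\phi_0(r/\delta)$. The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}[Initial surfaces]\label{lem:init}
For small $\delta>0$, there is a smooth family $N^{\delta,\lambda}$, $\lambda\in[-1,1]$, of closed, connected, embedded, $G$-invariant surfaces of genus $k-1$.
As $\delta\to0$, the following hold uniformly in $\lambda$.
\begin{enumerate}
\item[(a)] $\rho=\delta$, $w=(1+o(1))\delta\log(1/\delta)$, and $\gamma(N)=32\pi+o(1)$. The part in $\{r\ge2\rho\}$ consists of two radial graphs.
\item[(b)] $\vth\le\rho/r+o(1)$, $r|A|\le\sqrt2\,\pi+o(1)$, and $r^{m+1}|\nabla^mA|\le C_m$ for all $m$.
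\item[(c)] $\max|h|=(1+o(1))w$, $\|h\|^2=(32\pi+o(1))w^2$, and $|\int h|\le Cw^2$.
\item[(d)] $\|\phi_\delta\|=1+o(1)$ and $\|V-100\lambda w\phi_\delta\|\le11w$. In particular, $\|V\|\le120w$.
\end{enumerate}
\end{lemma}

\subsection{Admissible flows}
Let $\Lambda>120$ and $w_0>0$. We will fix $\Lambda$ first and then take $w_0$ small in terms of $\Lambda$.

\begin{definition}\label{def:adm}
A smooth solution of \eqref{rmcf} on an interval $[0,\tau_1]$ is \emph{admissible} if it starts from some $N^{\delta,\lambda}$ and, at every time, $w\le w_0$ and
\begin{equation}\label{adm}
w^{5/4}\le\rho\le w,\quad \max|h|\le\Lambda w,\quad \|V\|\le\Lambda w,\quad r|A|\le5,\quad \vth\le\frac\rho r+\frac1{10}.
\end{equation}
\end{definition}

In Sections~\ref{sec:main}--\ref{sec:mode}, $o(1)$ denotes a quantity that tends to zero as $w_0\to0$ with $\Lambda$ fixed, uniformly over admissible flows and times.
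The constants $c$ and $C$ do not depend on $\Lambda$; dependence on $\Lambda$ is shown by a subscript.
Since $\sqrt2\,\pi<5$, the inequalities \eqref{adm} are strict at $\tau=0$.

An admissible flow remains embedded and $G$-invariant, and $\gamma(N_\tau)\le33\pi$ by \eqref{var}.
On $\{r\ge2\rho\}$ we have $\vth\le3/5$.
Radial projection is therefore a covering of the connected set $S_\rho:=S\cap\{r\ge2\rho\}$.
It has two sheets, by continuity in time, and they are ordered by embeddedness. Thus
\[
N=N^+\cup N^-\cup\cK,\qquad N^\pm=\{z=u_\pm(y):y\in S_\rho\},\qquad \cK:=N\cap\{r\le2\rho\},
\]
with $u_-<u_+$ and $|Du_\pm|\le3/4$.
The rays through $P$ miss $N$, so $0\notin\Omega$.
Hence $\Omega$ lies between the sheets over $S_\rho$, and $\pm\zeta\ge1$ on $N^\pm$.

We use the interior estimates of Ecker and Huisken \cite{EH91}: a bound $|A|\le C/s$ in a backward parabolic ball of radius $s$ implies $|\nabla^mA|\le C_ms^{-m-1}$ at its center.
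The same holds in balls truncated at the initial time if the initial surface satisfies such bounds.
Taking $s=cr$, we obtain
\begin{equation}\label{der}
r^{m+1}\big(|\nabla^mA|+|\nabla^mV|\big)\le C_m\qquad\text{for all }m\ge0 .
\end{equation}
Now interpolate between \eqref{der} and $\|V\|\le\Lambda w$ on intrinsic balls of radius $cr$. Both bounds are invariant under scaling, so
\begin{equation}\label{eta}
\eta:=\max_N\big(r|V|+r^2|\nabla V|+r^3|\nabla^2V|\big)\le C(\Lambda w)^{4/5}\le w^{3/4}.
\end{equation}

\subsection{The a priori estimates}
The following two propositions are proved in Section~\ref{sec:shape}.

\begin{prop}[Shape of the necks]\label{prop:shape}
Fix $R\ge2$ and $m\ge2$. Along an admissible flow, $N\cap\{r\le R\rho\}$ consists of $k$ annuli.
After translation along the corresponding ray and dilation by $1/\rho$, each is $o(1)$-close in $C^m$ to a copy of $\cC_R$ coaxial with that ray.
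Moreover, on all of $N$,
\[
\vth\le\rho/r+o(1),\qquad r|A|\le\sqrt2\,\pi+o(1).
\]
\end{prop}

\begin{prop}[Balance law]\label{prop:bal}
Along an admissible flow, \eqref{law} holds and
\[
\max|h|\le(1+o(1))w,\qquad |\gamma(N)-32\pi|\le C\Lambda w^2 .
\]
In particular, $\frac34w\le\dot w\le w$.
\end{prop}

Let $\mu$ be the largest eigenvalue of $L$, and let $\psi>0$ be its eigenfunction with $\|\psi\|=1$.
Since $\mu$ is simple, $\psi$ is $G$-invariant and depends smoothly on the surface. Write
\[
V=a\psi+V^\perp,\qquad (V^\perp,\psi)=0,\qquad b:=\|V^\perp\| .
\]
The next proposition is proved in Section~\ref{sec:mode}.

\begin{prop}[Unstable mode]\label{prop:mode}
Along an admissible flow, $\rho^2\mu=\mu_0+o(1)$, and $Q(\phi)\ge-2\|\phi\|^2$ for all $G$-invariant $\phi\perp\psi$.
Moreover, for $\kappa\in\{\frac12,1\}$,
\begin{equation}\label{cone}
\frac d{d\tau}(b^2-\kappa a^2)\le4(b^2-\kappa a^2)-\frac14\mu a^2 .
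\end{equation}
\end{prop}

\subsection{Choice of the parameter $\lambda$}
Set $Z:=a^2-b^2-w^2$.

\begin{lemma}\label{lem:close}
One can fix $\Lambda$, and then $w_0$, so that the following hold along every admissible flow.
\begin{enumerate}
\item[(i)] At a time when $Z\le0$, all inequalities in \eqref{adm} are strict.
\item[(ii)] At a time when $Z\ge0$, we have $a\ne0$ and $\dot Z>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Propositions~\ref{prop:shape} and~\ref{prop:bal}, only the bound on $\|V\|$ needs proof in (i).
Let $\tau$ be the time in question.
We claim that some $s\in[0,\tau]$ with $s\ge\tau-1$ satisfies $\|V(s)\|^2\le C\Lambda w(\tau)^2$.
If $\tau\le1$, take $s=0$ and use Lemma~\ref{lem:init}(d) and the monotonicity of $w$.
If $\tau>1$, the claim follows from
\[
\int_{\tau-1}^\tau\|V\|^2\,ds=\gamma(N_{\tau-1})-\gamma(N_\tau)\le C\Lambda w(\tau)^2 .
\]

The function $Y:=b^2-\frac12a^2$ satisfies $Y\le\|V\|^2$, and $\dot Y\le4Y$ by \eqref{cone}.
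Hence $Y(\tau)\le C\Lambda w(\tau)^2$.
The assumption $Z\le0$ gives $a^2\le2Y+2w^2$. Therefore
\[
\|V\|^2=Y+\tfrac32a^2\le4Y+3w^2\le C\Lambda w^2 .
\]
We fix $\Lambda$ larger than this last constant $C$.

For (ii), $Z\ge0$ implies $a^2\ge w^2$ and $a^2\ge b^2$.
By \eqref{cone} with $\kappa=1$, we have $\dot Z\ge\frac14\mu a^2-2w^2$. This is positive because $\mu\ge cw_0^{-2}$.
\end{proof}

\begin{prop}\label{prop:shoot}
For every small $\delta$, there is $\lambda\in[-1,1]$ such that the flow from $N^{\delta,\lambda}$ is admissible until a time at which $w=w_0$.
\end{prop}
\begin{proof}
Suppose not. We first define an exit time $T(\lambda)$.
If $Z(0)\ge0$, set $T(\lambda)=0$.
Otherwise, let $T(\lambda)$ be the supremum of the times up to which the flow is admissible and $Z<0$.
This is finite because $\dot w\ge\frac34w$.
The bound $|A|\le5w(0)^{-5/4}$ shows that the flow extends smoothly past $T(\lambda)$.
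At that time $w<w_0$ by assumption, and \eqref{adm} is strict by Lemma~\ref{lem:close}(i).
Hence $Z(T(\lambda))=0$.

In both cases, the flow satisfies $w<w_0$ and the strict form of \eqref{adm} slightly beyond $T(\lambda)$.
By Lemma~\ref{lem:close}(ii), $Z>0$ just after $T(\lambda)$.
Continuous dependence on the initial surface now shows that $T$ is continuous.
Thus $\lambda\mapsto a(T(\lambda))$ is continuous, and it never vanishes.

We compute its sign at $\lambda=\pm1$. At $\tau=0$, \eqref{phi0} and Propositions~\ref{prop:shape} and~\ref{prop:mode} give
\[
(0.95-o(1))\mu\le-Q(\phi_\delta)\le\mu\,(\phi_\delta,\psi)^2+2\|\phi_\delta\|^2 .
\]
Since $\phi_\delta\ge0$ and $\psi>0$, it follows that $(\phi_\delta,\psi)\ge0.9$.
The part of $\phi_\delta$ orthogonal to $\psi$ has norm at most $0.3$.
By Lemma~\ref{lem:init}(d), for $\lambda=\pm1$ we have $\pm a\ge79w$ and $b\le41w$.
So $T(\pm1)=0$, and $a(T(\lambda))$ has opposite signs at the two endpoints. This is a contradiction.
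\end{proof}

\subsection{Completion of the proof of Theorem \ref{thm:an}}
Take $\delta_i\to0$ and the flows given by Proposition~\ref{prop:shoot}.
Translate time so that the $i$-th flow is defined on $[-T_i,0]$ and $w(0)=w_0$.
By Proposition~\ref{prop:bal}, $T_i\to\infty$ and
\[
w_0e^{\tau}\le w(\tau)\le w_0e^{3\tau/4}.
\]
Thus $\rho\ge w^{5/4}$ is bounded below on compact time intervals.
By \eqref{der}, a subsequence converges smoothly to a $G$-invariant solution of \eqref{rmcf} on $(-\infty,0]$.

Each limit surface consists of two radial graphs $u_-\le u_+$ over $S_\rho$ and $k$ embedded annuli in $\{r\le2\rho\}$.
On $\partial S_\rho$ we have $u_-<u_+$, by Proposition~\ref{prop:shape}.
Both functions solve the same parabolic equation, so the strong maximum principle gives $u_-<u_+$ on the connected set $S_\rho$.
Hence the limit surfaces are embedded, connected, and of genus $k-1$.

Finally, the restriction of the $i$-th flow to $[-T_i,\tau]$ is, up to a time shift, admissible with $w_0$ replaced by $w_0e^{3\tau/4}$.
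The error terms in Propositions~\ref{prop:shape} and~\ref{prop:bal} at time $\tau$ therefore tend to zero as $\tau\to-\infty$, uniformly in $i$.
These propositions pass to the limit and, together with \eqref{der}, give (i)--(iii). \qed

\section{The Necks and the Sheets: Proofs of Propositions \ref{prop:shape} and \ref{prop:bal}}\label{sec:shape}
\subsection{Shape of the necks}
We use the following results on a complete, connected, embedded minimal surface in $\R^3$ with finite total curvature \cite{Sc83}.
Each end is a graph of at most logarithmic growth, with slope tending to zero, over the exterior of a disc in a plane.
The surface is a plane if it has one end, and a catenoid if it has two.
We also use the theorems of Bers and Bernstein \cite{Os86}, which together say that a minimal graph over $\R^2\setminus\{0\}$ is affine.

\begin{proof}[Proof of Proposition \ref{prop:shape}]
It suffices to consider a sequence of time slices $N_i$ of admissible flows with $w\to0$, and to prove the assertions along a subsequence.

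\smallskip\noindent\textbf{Step 1: The scale of the waist.}
Since $H=\frac12\zeta-V$, the integrals $\int H^2$ are bounded.
By the Gauss--Bonnet theorem, so are the integrals $\int|A|^2$.
Simon's inequality \cite{Si93} bounds the area of a closed surface in a ball of radius $s$ by $Cs^2\int H^2$, so the area ratios are bounded as well.

Fix $p\in P$. By symmetry, there is $x_i\in N_i$ near $p$ with $r(x_i)=\rho_i$.
Let $q_i$ be the point on the ray through $p$ with $|q_i|=|x_i|$.
By \eqref{der} and \eqref{eta}, the surfaces $\rho_i^{-1}(N_i-q_i)$ subconverge smoothly, with finite multiplicity, to a complete embedded minimal surface $\Sigma$ of finite total curvature.
The functions $r/\rho_i$ converge to the distance $\bar r$ from the axis $\R p$.
With $e=p/2$, we have on $\Sigma$
\[
\min\bar r=1,\qquad |e^\top|\le\frac1{\bar r}+\frac1{10}.
\]

The second inequality shows that no end of $\Sigma$ is a graph over a plane parallel to the axis.
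So every end meets all distant lines parallel to the axis.
Since $N_i$ has two sheets over $S_{\rho_i}$, the surface $\Sigma$ has at most two ends, counted with multiplicity.
No component is a plane, because such a plane would meet the axis.
Hence $\Sigma$ is connected, has multiplicity one and two ends, and is a catenoid.

The surface $\Sigma$ is invariant under a nontrivial rotation about $\R p$.
Its own axis is therefore $\R p$ or perpendicular to $\R p$, and the second case has been excluded.
Its waist radius is $\min\bar r=1$.

It follows that the two circles of $N_i\cap\{r=R\rho_i\}$ near $p$ bound an annulus that converges, after rescaling, to $\cC_R$.
Any other component of $N_i\cap\{r\le R\rho_i\}$ near $p$ would have no boundary, which is impossible because $N_i$ is connected.

\smallskip\noindent\textbf{Step 2: The pointwise bounds.}
Let $x_i\in N_i$ be arbitrary, and put $r_i=r(x_i)$.
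If $r_i/\rho_i$ is bounded, the bounds follow from Step~1, since $|e^\top|=1/\bar r$ and $|A|=\sqrt2/\bar r^2$ on $\Sigma$.
If $r_i$ is bounded below, we use that $u_\pm\to0$ smoothly away from $P$, by \eqref{adm} and \eqref{der}.
Then $\vth(x_i)\to0$ and $|A|(x_i)\to1/\sqrt2$, while $r_i\le2\pi$.

There remains the case $\rho_i\ll r_i\ll1$.
Dilate the sheet through $x_i$ by $1/r_i$, about the point at the height of $x_i$ on the nearest ray.
By the slope bound, \eqref{der}, and \eqref{eta}, it subconverges smoothly to a minimal graph over $\R^2\setminus\{0\}$.
This graph is affine and invariant under a nontrivial rotation, so it is constant.
Thus $\vth(x_i)\to0$ and $r_i|A|(x_i)\to0$.
\end{proof}

\subsection{The balance law}
\begin{proof}[Proof of Proposition \ref{prop:bal}]
We begin with some consequences of Proposition~\ref{prop:shape}. First, $\gamma(\cK)\le C\rho^2$.
Next, for each fixed $R$, the oscillation of $z$ on $N\cap\{r\le R\rho\}$ is $(2\arccosh R+o(1))\rho$, and it is at most $3\Lambda w$. Hence
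\begin{equation}\label{small}
\rho=o(w).
\end{equation}
Finally, let $n$ be the outward conormal of $\cK$. The unit catenoid has flux $2\pi$, and $\nabla h=\frac12x^\top$.
So each boundary circle $\Gamma$ of $N^\pm$ satisfies
\begin{equation}\label{flux}
\int_\Gamma\partial_nh=\pm(2\pi+o(1))\rho .
\end{equation}
From \eqref{ids} and \eqref{adm} we also have
\begin{equation}\label{grad}
\|\cL h\|\le C\Lambda w,\qquad \|\nabla h\|^2\le\|h\|\,\|\cL h\|\le C\Lambda w\|h\|\le C\Lambda^2w^2 .
\end{equation}

\smallskip\noindent\textbf{Step 1: The equation for $w$.}
By \eqref{graph} and \eqref{grad},
\begin{equation}\label{vol}
32\pi w=\int_{S_\rho}(u_+-u_-)\,dy+O_\Lambda(w^2)=\int_{N^+}h-\int_{N^-}h+O_\Lambda(w^2).
\end{equation}
On $N^\pm$ we have $\frac12\zeta=\pm1+O(|h|+|\nabla h|^2)$. Hence \eqref{ids} gives
\[
V=\pm(\cL h+h)+O\big(|V|(|h|+|\nabla h|^2)\big).
\]
We use $|V|\le\eta/\rho$, \eqref{eta}, and $\rho\ge w^{5/4}$ to estimate
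\[
\int_N|V|(|h|+|\nabla h|^2)+\int_\cK|V|\le C_\Lambda\big(w^2+w^{11/4}\rho^{-1}+\rho w\big)=o(\rho).
\]
By \eqref{flux}, $\int_{N^\pm}\cL h=\mp(2\pi k+o(1))\rho$. Together with \eqref{vol}, this yields
\[
32\pi\dot w=\int_NV=32\pi w-(4\pi k+o(1))\rho .
\]
This is the second relation in \eqref{law}. By \eqref{small}, $\dot w=(1+o(1))w$ and $\frac34w\le\dot w\le w$.

\smallskip\noindent\textbf{Step 2: The sheets have almost constant height.}
Let $\bar h:=\int_Nh$. By \eqref{var} and \eqref{ids},
\[
\Big|\frac{d\bar h}{d\tau}-\bar h\Big|=\Big|\int hV^2\Big|\le\Lambda^3w^3 .
\]
For $s\le\tau$ we have $w(s)\le e^{-3(\tau-s)/4}w(\tau)$. So Lemma~\ref{lem:init}(c) gives
\[
|\bar h(\tau)|\le Ce^\tau w(0)^2+\Lambda^3\int_0^\tau e^{\tau-s}w(s)^3\,ds\le C_\Lambda w(\tau)^2 .
\]
Combine this with \eqref{vol} and $\gamma(N^\pm)=16\pi+o(1)$. The mean of $h$ over $N^\pm$ is then $\pm w+o(w)$.

Set $X:=\|h\|^2-32\pi w^2$.
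The Poincar\'e inequality on $S_\rho$ holds with a constant independent of $\rho$, since functions extend across the small discs with comparable Dirichlet energy. Hence
\begin{equation}\label{X}
X=\sum_\pm\int_{N^\pm}(h\mp w)^2+o(w^2)\le C\|\nabla h\|^2+o(w^2).
\end{equation}
By \eqref{var} and \eqref{ids}, $\frac d{d\tau}\|h\|^2\le2\|h\|^2-2\|\nabla h\|^2$.
Using $\dot w=(1+o(1))w$ and $|X|\le C_\Lambda w^2$, we obtain
\[
\frac d{d\tau}\frac X{w^2}\le-2\frac{\|\nabla h\|^2}{w^2}+o(1)\le-c\frac X{w^2}+o(1).
\]
Since $X=o(w^2)$ initially, it follows that at all times
\begin{equation}\label{const}
\int_{N^\pm}(h\mp w)^2=o(w^2).
\end{equation}

\smallskip\noindent\textbf{Step 3: The bounds on $h$ and on the area.}
Fix $\vep>0$. For $s\ge(1+\vep)w$, put $U_s=\{h>s\}$ and $v=(h-s)_+$.
By \eqref{const}, $\gamma(U_s)=o(1)$, and therefore $\int_{U_s}H^2=o(1)$.
The Michael--Simon inequality \cite{MS73}, $\|v\|\le C\int(|\nabla v|+|H|v)$, then gives
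\[
\|v\|\le C\gamma(U_s)^{1/2}\|\nabla v\| .
\]
We also have $\|\nabla v\|^2\le\|\cL h\|\,\|v\|$. Hence, for $s'>s$,
\[
(s'-s)\,\gamma(U_{s'})^{1/2}\le\|v\|\le C\Lambda w\,\gamma(U_s).
\]
So raising $s$ by $2C\Lambda w\gamma(U_s)^{1/2}$ at least halves $\gamma(U_s)^{1/2}$.
Summing the resulting geometric series gives $\max h\le(1+\vep+o(1))w$.
The same argument applies to $-h$, so $\max|h|\le(1+o(1))w$.

In particular $\|h\|\le Cw$, and \eqref{grad} improves to $\|\nabla h\|^2\le C\Lambda w^2$. By \eqref{graph},
\[
|\gamma(N)-32\pi|\le C\big(\max h^2+\|\nabla h\|^2+\rho^2\big)\le C\Lambda w^2 .
\]

\smallskip\noindent\textbf{Step 4: Matching.}
Fix $p\in P$ and $r_1\in(0,r_0)$.
For $2\rho\le s\le r_1$, let $\Gamma_s\subset S$ be the circle of radius $s$ about $p$. Its length is $2\pi\sigma(s)$, where $\sigma(s):=2\sin(s/2)$.
By conformal invariance, the weighted flux of $\nabla h$ through the curve of $N^\pm$ over $\Gamma_s$ is
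\[
\Phi_\pm(s)=\int_{\Gamma_s}e^{u_\pm-h}\frac{\partial_ru_\pm}{\sqrt{1+|Du_\pm|^2}}\,d\cH^1 .
\]
The divergence theorem, \eqref{flux}, and \eqref{grad} give $\Phi_\pm(s)=\pm(2\pi+o(1))\rho+O(\Lambda ws)$.
Let $\bar u_\pm(s)$ be the mean of $u_\pm$ on $\Gamma_s$. Then
\begin{equation}\label{ubar}
\bar u_\pm'(s)=\pm\frac{(1+o(1))\rho}{\sigma(s)}+O(\Lambda w)+O\Big(\frac1s\int_{\Gamma_s}|Du_\pm|^3\,d\cH^1\Big).
\end{equation}

We integrate the last term in $s$. Fix $\vep>0$.
The range $s\le\vep w$ contributes $O(\vep w)$, because the slope is bounded.
For $s\ge\vep w$, Proposition~\ref{prop:shape} and \eqref{small} give $|Du_\pm|=o(1)$.
So this range contributes at most $o(1)\|\nabla h\|^2/(\vep w)=o(w)$.
Since $\vep$ is arbitrary, the total is $o(w)$.

We also have $\bar u_+(2\rho)-\bar u_-(2\rho)=O(\rho)$. Integrating \eqref{ubar}, we find for $s\in[r_1/2,r_1]$ that
\[
\bar u_+(s)-\bar u_-(s)=(2+o(1))\rho\log\frac1\rho+O(\Lambda r_1w)+o(w).
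\]
By \eqref{const}, the average of the left side over this interval is $2w+o(w)$.
Since $r_1$ is arbitrary, the first relation in \eqref{law} follows.
\end{proof}

\section{The Unstable Mode: Proof of Proposition \ref{prop:mode}}\label{sec:mode}
All functions in this section are $G$-invariant. Set
\[
\ell:=\log\frac1\rho,\qquad \|\phi\|_*^2:=\int_N|\nabla\phi|^2+\frac{\phi^2}{r^2},\qquad \cD(\phi):=Q(\phi)+2\|\phi\|^2 .
\]
We write $\|\phi\|_\cK$ for the norm $\|\phi\|_*$ taken over $\cK$ only.
By \eqref{ids}, \eqref{adm}, and \eqref{eta},
\begin{equation}\label{E}
E:=L\zeta-\zeta\quad\text{satisfies}\quad|E|\le C\eta r^{-2},\qquad\text{and}\qquad\eta\ell^2=o(1).
\end{equation}

\subsection{The spectral gap}
\begin{lemma}\label{lem:gap}
Along an admissible flow, $\rho^2\mu=\mu_0+o(1)$, $\|\psi\|_*\le C/\rho$, and
\begin{equation}\label{gap}
\|\phi\|_*^2\le C\ell^2\,\cD(\phi)\qquad\text{for all }\phi\perp\psi .
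\end{equation}
\end{lemma}
\begin{proof}
\textbf{Step 1: The top eigenvalue.}
Transplanting test functions from $\cC$ gives $\rho^2\mu\ge\mu_0-o(1)$.
For the converse, fix $R\ge2$ and take cutoffs with $\chi_1^2+\chi_2^2=1$ and $|\nabla\chi_j|\le C/(R\rho)$.
Choose $\chi_1$ supported in $\{r\le2R\rho\}$ and $\chi_2$ supported in $\{r\ge R\rho\}$. Then
\[
\mu=-Q(\psi)\le-Q(\chi_1\psi)-Q(\chi_2\psi)+C(R\rho)^{-2}.
\]
The first term is at most $(\mu_0+o(1))\rho^{-2}$, by Proposition~\ref{prop:shape}.
The second is at most $25(R\rho)^{-2}+\frac12$.
Since $R$ is arbitrary, $\rho^2\mu=\mu_0+o(1)$.
The bound on $\|\psi\|_*$ follows from $Q(\psi)<0$, $|A|\le5/\rho$, and $r\ge\rho$.

\smallskip\noindent\textbf{Step 2: Reduction to the necks.}
On the sheets, write $\phi=\zeta q$. Then
\[
|\nabla\phi|^2=\zeta^2|\nabla q|^2+\la\nabla\zeta,\nabla(\zeta q^2)\ra .
\]
Integration by parts gives
\begin{equation}\label{split}
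\cD(\phi)=B(\phi)+\|\phi\|^2+\int_{N^+\cup N^-}\Big(\zeta^2|\nabla q|^2-\frac E\zeta\phi^2\Big),
\end{equation}
where
\[
B(\phi):=\int_\cK\Big(|\nabla\phi|^2-(|A|^2-\tfrac12)\phi^2\Big)-\int_{\partial\cK}\frac{\partial_n\zeta}\zeta\phi^2 .
\]
The associated bilinear form satisfies $B(\zeta,\phi)=-\int_\cK E\phi$. Hence
\begin{equation}\label{Bzeta}
|B(\zeta,\phi)|\le C\eta\|\phi\|_\cK .
\end{equation}

\smallskip\noindent\textbf{Step 3: The limiting form.}
Parametrize $\cC_2$ by $(\cosh s\cos\theta,\cosh s\sin\theta,s)$ for $|s|\le s_0:=\arccosh2$.
By Proposition~\ref{prop:shape}, we can identify one rescaled neck with $\cC_2$ by a map that is $o(1)$-close to the identity and commutes with the stabilizer.
Under this identification, $\zeta$ tends to $\pm2\tanh s$, and $B=kB_0+o(1)\|\cdot\|_\cK^2$. Here
\[
B_0(\phi)=\iint\big(\phi_s^2+\phi_\theta^2-2\sech^2\!s\;\phi^2\big)\,ds\,d\theta-\beta_0\sum_\pm\int\phi(\pm s_0,\theta)^2\,d\theta,
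\]
with $\beta_0=\sech^2s_0/\tanh s_0<\frac12$.

Since the stabilizer is nontrivial, only the Fourier modes $j=0$ and $|j|\ge2$ occur.
Since $s_0>1$, we have the trace inequality $\sum_\pm f(\pm s_0)^2\le\int(f'^2+2f^2)\,ds$.
Together with $j^2\ge4$, it shows that $B_0$ is coercive on the modes $|j|\ge2$.
For $j=0$ we have a Sturm--Liouville problem with Robin conditions.
The function $\tanh s$ is an eigenfunction with eigenvalue zero and has one zero, so it is the second eigenfunction.

Thus $B_0$ is coercive on the space $\mathcal W$ of functions orthogonal to the first two eigenfunctions.
It follows that $B\ge c\|\cdot\|_\cK^2$ on $\mathcal W$. Note that $\zeta\notin\mathcal W$.

\smallskip\noindent\textbf{Step 4: Coercivity on a hyperplane.}
Let $\mathcal Y$ be the space of $\phi$ such that $\phi|_\cK=\beta\zeta+\phi'$ with $\beta\in\R$ and $\phi'\in\mathcal W$. It has codimension one.
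For $\phi\in\mathcal Y$, set
\[
\cM:=\|\phi'\|_\cK^2+\|\phi\|^2+\int_{N^+\cup N^-}|\nabla q|^2 .
\]
Apply the Cauchy--Schwarz inequality along radial segments of $S_\rho$ that end in $\{r_0\le r\le2r_0\}$. This gives
\[
\frac1s\int_{N^\pm\cap\{r=s\}}q^2\le C\ell\cM\qquad\text{for }2\rho\le s\le r_0 .
\]
Integrating against $ds/s$, we get $\int_{N^\pm}q^2r^{-2}\le C\ell^2\cM$.
Taking $s=2\rho$ and using $\beta=q-\phi'/\zeta$ on $\partial\cK$, we get $\beta^2\le C\ell\cM$.
Since $|\nabla\zeta|\le C/r$, these bounds imply $\|\phi\|_*^2\le C\ell^2\cM$.

On the other hand, \eqref{E}, \eqref{split}, \eqref{Bzeta}, and Step~3 give $\cD(\phi)\ge(c-C\eta\ell^2)\cM$. Therefore
\begin{equation}\label{hyper}
\cD(\phi)\ge c\ell^{-2}\|\phi\|_*^2\qquad\text{for }\phi\in\mathcal Y .
\end{equation}

\smallskip\noindent\textbf{Step 5: Conclusion.}
Since $\cD(\psi)=2-\mu<0$, we have $\psi\notin\mathcal Y$.
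Given $\phi\perp\psi$, choose $\alpha$ with $\phi+\alpha\psi\in\mathcal Y$. Then
\[
\cD(\phi)=\cD(\phi+\alpha\psi)+(\mu-2)\alpha^2\ge c\ell^{-2}\|\phi+\alpha\psi\|_*^2+c\|\alpha\psi\|_*^2,
\]
by \eqref{hyper} and Step~1. This proves \eqref{gap}.
\end{proof}

\subsection{The cone condition}
\begin{proof}[Proof of Proposition \ref{prop:mode}]
In view of Lemma~\ref{lem:gap}, only \eqref{cone} remains. Write $\cD=\cD(V^\perp)\ge0$. By \eqref{var},
\begin{equation}\label{I}
\frac d{d\tau}(a^2+b^2)=-2Q(V)-\int V^4\le2\mu a^2-2\cD+4b^2
\end{equation}
and
\begin{equation}\label{adot}
\dot a-\mu a=a(\psi,\dot\psi)+(V^\perp,\dot\psi)-\int V^3\psi .
\end{equation}

Differentiating $\|\psi\|=1$ gives $0\le(\psi,\dot\psi)=\frac12\int V^2\psi^2\le\eta^2\rho^{-2}$. By Lemma~\ref{lem:gap},
\[
\Big|\int V^3\psi\Big|\le\eta^2\|V\|_*\|\psi\|_*\le C\eta^2\big(\rho^{-2}|a|+\rho^{-1}\ell\,\cD^{1/2}\big).
\]

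For the middle term in \eqref{adot}, let $\phi\perp\psi$ solve $(\mu-L)\phi=V^\perp$.
On $\psi^\perp$ we have $L\le2$, so the spectral theorem gives $\cD(\phi)\le(\mu-2)^{-2}\cD$.
By \eqref{gap},
\[
\|\phi\|_*\le C\ell\rho^2\cD^{1/2}.
\]
Differentiate the identity $Q(\psi,\phi)+\mu(\psi,\phi)=0$ in time, keeping the test function $\phi$ fixed. We obtain
\[
(V^\perp,\dot\psi)=-\dot Q(\psi,\phi)+\mu\int V^2\psi\phi,
\]
where $\dot Q$ is the derivative of the bilinear form. By \eqref{var} and \eqref{eta},
\[
|\partial_\tau\mathbf g|+V^2\le C\eta r^{-2},\qquad \big|\partial_\tau|A|^2\big|\le C\eta r^{-4}.
\]
It follows that
\[
|(V^\perp,\dot\psi)|\le C\eta\rho^{-2}\|\psi\|_*\|\phi\|_*\le C\eta\ell\rho^{-1}\cD^{1/2}.
\]

Since $\eta\ell=o(1)$ and $\rho^{-2}\le C\mu$, these estimates and \eqref{adot} give
\[
\frac d{d\tau}a^2=2\mu a^2+o(1)(\mu a^2+\cD).
\]
Subtract $1+\kappa$ times this identity from \eqref{I}. For $\kappa\in\{\frac12,1\}$, we get
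\[
\frac d{d\tau}(b^2-\kappa a^2)\le4b^2-(2\kappa-o(1))\mu a^2-(2-o(1))\cD\le4b^2-\tfrac12\mu a^2 .
\]
Since $\mu\ge16$, this implies \eqref{cone}.
\end{proof}

\section{Proof of Theorem \ref{thm:geo}}\label{sec:geo}
Let $k=g+1$, let $N_\tau$ be given by Theorem~\ref{thm:an}, and set $M_t=\sqrt{-t}\,N_{-\log(-t)}$ for $t\le-1$.

\subsection{The tangent flow and the entropy: proof of \textup{(i)}--\textup{(ii)}}
Away from $P$, the surfaces $N_\tau$ converge smoothly to two copies of $S$.
Their total area tends to $32\pi$, which is twice the area of $S$. So no area concentrates at $P$, and (i) follows.

By Huisken's monotonicity formula \cite{Hu90}, for $x_0\in\R^3$, $s>0$, and $t'<t$,
\[
\frac1{4\pi s}\int_{M_t}e^{-\frac{|x-x_0|^2}{4s}}\,d\cH^2\le\frac1{4\pi(s+t-t')}\int_{M_{t'}}e^{-\frac{|x-x_0|^2}{4(s+t-t')}}\,d\cH^2 .
\]
By (i), the right side tends to $32\pi/(4\pi e)=8/e$ as $t'\to-\infty$. Hence $\Ent(M_t)\le8/e$.
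The choice $x_0=0$, $s=|t|$ shows that $\Ent(M_t)\to8/e$.

\subsection{The necks and the curvature: proof of \textup{(iii)}--\textup{(iv)}}
By \eqref{law}, $\dot w=(1+o(1))w$. Hence $\log(1/w)$ and $\log(1/\rho)$ both equal $(1+o(1))|\tau|$. Using \eqref{law} again,
\[
\frac d{d\tau}(\log w-\tau)=-\frac{k/8+o(1)}{|\tau|}.
\]
Integration gives
\[
w=e^\tau|\tau|^{k/8+o(1)},\qquad \rho=e^\tau|\tau|^{k/8-1+o(1)} .
\]
The waist radius of $M_t$ is $(1+o(1))|t|^{1/2}\rho$, where $e^\tau=1/|t|$ and $k/8-1=(g-7)/8$.
Together with Theorem~\ref{thm:an}(ii), this proves (iii).

On $\{r\le4\rho\}$, the maximum of $|A|$ on $N_\tau$ is $(\sqrt2+o(1))/\rho$. Elsewhere, $|A|\le5/(4\rho)$.
Therefore $\max_{M_t}|A|=(\sqrt2+o(1))|t|^{-1/2}\rho^{-1}$, which is (iv). \qed

\appendix
\section{Proof of Lemma \ref{lem:init}}\label{app}
Here $o(1)$ refers to $\delta\to0$.
Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,r_0]$, and equal to $0$ on $[2r_0,\infty)$.
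Put $\epsilon:=100\lambda\delta\log(1/\delta)$ and $\sigma(s)=2\sin(s/2)$. For $s\ge\delta$, define
\[
f(s):=\chi(s)\Big(\sigma(\delta)+\frac\epsilon\delta\int_\delta^s\phi_0(s'/\delta)\sigma(s')\,ds'\Big),\qquad
u(s):=\int_\delta^{\min\{s,2r_0\}}\frac{f}{\sqrt{\sigma^2-f^2}}\,ds' .
\]
Since $\phi_0$ has compact support, $f=(1+o(1))\delta\chi$ and $f'=o(1)$.
So $\sigma-f$ has a simple zero at $\delta$ and is positive on $(\delta,2r_0]$.
Near $\delta$, the function $u$ is $\sqrt{s-\delta}$ times a smooth positive function of $(s,\lambda)$. Hence
\[
N^{\delta,\lambda}:=\{r\ge\delta,\ |z|=u(r)\}
\]
is a smooth family of closed, embedded, $G$-invariant surfaces with $\rho=\delta$.
Each consists of two spheres joined by $k$ necks, so it is connected and has genus $k-1$.

The formula for $u$ has three consequences.
\begin{itemize}
\item $\delta^{-2}u(\delta s)^2\to(\arccosh s)^2$ smoothly on compact subsets of $[1,\infty)$.
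\item $|u^{(m)}(s)|\le C_m\delta s^{-m}$ for $s\ge2\delta$ and $m\ge1$.
\item $u$ is nondecreasing, and $u(s)=(1+o(1))\delta\log(1/\delta)$ for each fixed $s>0$.
\end{itemize}
By the first, the rescaled necks converge to $\cC$. In particular, $\|\phi_\delta\|\to1$, and $r|A|\le\sqrt2+o(1)$ on $\{r\le R\delta\}$ for each fixed $R$.
By the second, $r|A|\le\sqrt2\,\pi+C/R+o(1)$ on $\{r\ge R\delta\}$.
The two together give the bounds on $\nabla^mA$.
Since $\vth=f/\sigma$ for $r\le2r_0$ and $\vth=0$ elsewhere, (b) follows.

The third consequence and \eqref{graph} give (a) and the first two statements in (c).
The surface is symmetric under $z\mapsto-z$ in the product metric $\mathbf g_S+dz^2$, and $he^{z-h}=z+O(z^2)$. Thus $\int h=O(w^2)$, which completes (c).

It remains to prove (d). Let $H_0$ be the mean curvature in the product metric, and put $\nu_z:=\zeta/|x|$.
Since $u'/\sqrt{1+u'^2}=f/\sigma$, we have $H_0=-f'/\sigma$ for $r\le2r_0$, and $H_0=0$ elsewhere.
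The conformal change formula gives $H=e^{-z/2}(H_0+\nu_z)$, while $\frac12\zeta=e^{z/2}\nu_z$. Therefore
\[
V=-e^{-z/2}H_0+2\sinh(z/2)\,\nu_z .
\]
We have $-H_0=\epsilon\phi_\delta+O(\delta)$ and $\epsilon=(1+o(1))100\lambda w$. Consequently,
\[
\|V-100\lambda w\phi_\delta\|\le\big(\sqrt{32\pi}+o(1)\big)w\le11w . \qed
\]

\end{document}
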